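# A spectral gap at phase coexistence for a dynamic $\varphi^4_3$-model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $\varphi^4_3$-model on the whole space in its two-phase region, with the negative mass term smeared over a fixed, arbitrarily short distance. At low temperature we prove that each of the two pure phases satisfies a spectral gap inequality, although the log-Sobolev inequality fails. This is the exponential relaxation predicted by Huse and Fisher in dimension three. The proof rests on translation invariance. A droplet that is cheap to keep alive is also cheap to move, and by the FKG inequality it can be moved in many directions at once. This produces more droplets than the Peierls estimate allows.

**MSC 2020:** 60H17, 47D07, 82C26

## 1 Introduction

This paper is about the equilibrium states of
$$(\partial_t-\Delta+1)\varphi=\theta\,\rho*\rho*\varphi-\lambda\varphi^3+\infty\varphi+\sqrt2\,\xi\qquad\text{on }\mathbb R_{>0}\times\mathbb R^3. \tag{1.1}$$
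Here $\xi$ is space-time white noise, $\infty\varphi$ stands for the usual $\varphi^4_3$ counterterms, and $\theta>1$. The function $\rho$ is a smooth even probability density supported in the unit ball; its support may be as small as we like. Formally, $\rho=\delta$ gives the dynamic $\varphi^4_3$-model with negative mass $1-\theta$. Small $\lambda$ corresponds to low temperature. We write $\nu^+$ for the plus state, defined in Section 2.

Relaxation in the one-phase region is well understood. Kunick and Tsatsoulis [KT22] derived a spectral gap for $\varphi^4_2$ on a torus at large mass from the linearized equation, and asked what happens at large scales. Bauerschmidt and Dagallier [BD24] proved a log-Sobolev inequality, uniform in the volume, whenever the susceptibility is finite. Ergodicity in infinite volume was established in [BDW25, DHYZ25, PW26].

In the two-phase region the gap on a torus is exponentially small in the surface area [CGW22], because the field must tunnel between the phases. Within a single phase, the slow objects are droplets of the opposite phase. A droplet of radius $r$ should live for a time $r^2$, and its probability is $\exp(-cr^{d-1})$. On this basis Huse and Fisher [HF87] predicted stretched exponential relaxation for $d=2$ and exponential relaxation for $d\ge3$. Dimension three is borderline, so a proof cannot afford to lose even a logarithm.

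For the planar Ising model, Bodineau and Martinelli [BM02] showed that the gap with plus boundary conditions closes. Quasi-polynomial and polynomial mixing were proved in [LMST13] and [GG26]. The three-dimensional gap is discussed as an open problem in [BM02, CMST11]. We are not aware of a published result of the following kind for a short-range model in three dimensions.

**Theorem 1.1.** *For every $\theta>1$ and every $\rho$ there exist $\lambda_*>0$ and $C<\infty$ with the following property. For $0<\lambda\le\lambda_*$ the state $\nu^+$ has strictly positive magnetization, and*
$$\operatorname{Var}_{\nu^+}\Phi\le C\,\mathbb E_{\nu^+}\|D\Phi\|_{L^2(\mathbb R^3)}^2 \tag{1.2}$$
*for every cylindrical functional $\Phi$.*

In particular, a symmetric Markov semigroup whose Dirichlet form is the closure of $\mathbb E_{\nu^+}\|D\Phi\|^2$ converges in $L^2(\nu^+)$ at rate $1/C$. The same holds for the minus state.

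**Remark 1.2.** The state $\nu^+$ does not satisfy a log-Sobolev inequality (see Section 4). Criteria that yield such an inequality, like that of Bakry–Émery or the one used in [BD24], therefore cannot prove (1.2).

**Remark 1.3.** The smearing does not affect the singular part of (1.1). Our proof does use it, however: $\lambda_*$ depends on $\rho$, and we do not treat $\rho=\delta$. The auxiliary field of Section 2 must be smooth so that we can apply the GHS inequality and take its gradient.

Several ingredients are borrowed. The Gaussian decoupling of the interaction is used as in [BB19]. The Peierls argument is in the spirit of the one for Kac models [CP96]. The fractional moments in Section 5 are inspired by [AM93]. The main new step is Proposition 3.5.

### 1.1 Notation

Constants $c,C$, and those hidden in $\lesssim$, do not depend on $\lambda$, which is always assumed small. A cylindrical functional is a $C_b^\infty$ function of finitely many $\varphi(f_i)$ with $f_i\in C_c^\infty$. We identify $z\in\mathbb Z^3$ with the *block* $\Box_z=z+[0,1)^3$ and write $B_r=B(0,r)$. For a small constant $\varepsilon$ fixed below, we set
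$$[d]_x=\sup_y e^{-\varepsilon|x-y|}|d(y)|.$$

A finite set $S\subset\mathbb Z^3$ is a *Frostman set* if $|S\cap Q|\le\ell(Q)^2$ for every dyadic cube $Q$ of side $\ell(Q)\ge1$. Suppose $S$ is a maximal Frostman subset of a finite set $P$. The maximal cubes in which equality holds then cover $P$ and satisfy $\sum\ell(Q)^2=|S|$.

We write $\operatorname{Ent}$ for relative entropy and $\mathsf H$ for Shannon entropy. For a random pair $(S,U)$ with $S$ discrete and any probability measure $\mathbb P'$,
$$\mathbb E\Psi(S,U)\le \mathbb E\log\int e^{\Psi(S,\cdot)}d\mathbb P'+\operatorname{Ent}(U|\mathbb P')+\mathsf H(S). \tag{1.3}$$
This is the entropy inequality applied conditionally on $S$.

### 1.2 Outline

Section 2 introduces an auxiliary field and its dynamics. Section 3 reduces the contraction of this dynamics to two statements about a hypothetical slow droplet. Section 4 deduces Theorem 1.1, and Section 5 proves the two statements. The appendices contain the equilibrium estimates and a memory estimate.

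## 2 General framework

Let $\mu$ be the weakly coupled $\varphi^4_3$-measure of unit mass on $\mathbb R^3$, obtained as a limit of the lattice approximation. It corresponds to $\theta=0$. Let $\mu_g\propto e^{\varphi(g)}\mu$, with mean $\langle\varphi\rangle_g$. We use the following known facts.

**Proposition 2.1.** *The following hold uniformly for small $\lambda$.*

1. *The two-point function $G$ of $\mu$ satisfies $\int G(x)e^{c|x|}dx\le C$. The renormalized perturbation series of the moments of $\mu$ are asymptotic as $\lambda\to0$.*
2. *We have $0\le\operatorname{Cov}_g(\varphi(x),\varphi(y))\le G(x-y)$, and $\langle\varphi\rangle_{g+g'}-\langle\varphi\rangle_{g-g'}\le2\langle\varphi\rangle_{g'}$ for $g'\ge0$.*
3. *For $g\ge0$ the covariance is decreasing in $g$ (GHS), and $s\mapsto\mu(e^{s\varphi(g)})$ has only imaginary zeros (Lee–Yang).*
4. *We have $\operatorname{Var}_{\mu_g}\Phi\lesssim\mathbb E_{\mu_g}\|D\Phi\|^2$, uniformly in $g$.*

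For (1) see [FO76, MS76, BFS83, BF84]. Item (2) is [DSS23, Theorem 1.1, Corollary 1.3, Remark 1.5], and (3) is in [SG73]. Item (4) is [BD24, Theorem 1.1(ii)]. That theorem is stated for $g=0$, but its proof bounds the Hessian of the renormalized potential uniformly in its argument, and $g$ only shifts this argument. By (1) and (2), the definition of $\mu_g$ extends to fields of subexponential growth.

For a distribution $Y$ we always write $h=\rho*Y$, and we set
$$F(Y)=\sqrt\theta\,\rho*\langle\varphi\rangle_{\sqrt\theta h}.$$
The map $F$ is odd, increasing and translation covariant. It is the gradient of a convex functional $\mathcal W$. The next lemma is proved in Appendix A.

**Lemma 2.2.** *There is a constant field $a\asymp\lambda^{-1/2}$ with $F(a)=a$. On constants, $F(s)\ge s$ for $s\in[0,a]$, and*
$$\mathcal V(s):=\int_a^s(s'-F(s'))\,ds'\gtrsim(|s|-a)^2 .$$
*There are constants $\delta,\kappa,c_0,\Theta_0>0$ and even kernels $k\asymp e^{-c_0|x|}$ and $0\le k_0\lesssim k$, with $|\nabla k|\lesssim k$, $\int k\le1-4\kappa$ and $k_0*\rho\le k$, such that the following hold for $\varepsilon\le c_0/100$.*

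*(a) $|F(Y)-F(Y')|\lesssim k*|h-h'|$.*

*(b) $|F(Y)|\le a+k_0*|h|$ and $|F(Y+d)-F(Y)|\le2a+k*|d|$. If $h\ge(1-2\delta)a$, then $|F(Y)-a|\le k_0*|h-a|$.*

*(c) Put*
$$b(Y,x)=1-\exp\Big(-\int e^{-c_0|x-y|}\big((1-\delta)a-h(y)\big)_+^2dy\Big).$$
*If $[(h_1\wedge h_2-h)_+]_x\lesssim a^{0.9}$, then*
$$0\le DF(Y)(x,y)\le\big(1+\Theta_0b(Y_1,x)+\Theta_0b(Y_2,x)\big)k(x-y).$$

The function $b(\cdot,x)$ is decreasing, and it is Lipschitz for $[h]_x$. We fix $\varepsilon\le\min(c_0/100,\kappa/4)$ such that $\int ke^{4\varepsilon|x|}\le\int k+\kappa$. The large parameter of the paper is
$$\beta=a^2 .$$

Let $\Lambda$ be a cube made of blocks. Let $\pi_\Lambda$ be the law of a field $Y$ which equals $a$ outside $\Lambda$ and has density proportional to $e^{\mathcal W(Y)}$ with respect to white noise on $\Lambda$. Gaussian integration gives
$$\int\mu_{\sqrt\theta h}\,d\pi_\Lambda\ \propto\ \exp\Big(\frac\theta2\int_\Lambda(\rho*\varphi)^2\Big)\mu_{\sqrt\theta a\rho*1_{\Lambda^c}}.$$
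This is the Gibbs measure of (1.1) with plus boundary condition. Average $\pi_\Lambda$ over the choice of origin in $\Lambda$, and let $\pi$ be any limit point as $\Lambda\uparrow\mathbb R^3$. Then $\pi$ is translation invariant, and we define
$$\nu^+=\int\mu_{\sqrt\theta h}\,d\pi .$$

A block is *bad* if neither $|h-a|\le\delta a/4$ nor $|h+a|\le\delta a/4$ holds throughout it. It is *low* if $\inf h<(1-\delta/2)a$ on it. The following estimates are proved in Appendix B. They also give the tightness needed above.

**Proposition 2.3.** *Under $\pi_\Lambda$ and $\pi$ the following hold.*

1. *$\mathbb E\exp(c\beta\,\#\{z\in P:z\text{ bad}\})\le e^{|P|}$ for every finite $P$.*
2. *If $\mathfrak n$ is a finite sum of Dirac masses on $\mathbb Z^3$ with $\mathfrak n(Q)\le2\ell(Q)^2$ for all dyadic $Q$, then*
$$\mathbb E\exp\big(c\beta\,\mathfrak n\{z:\inf\nolimits_{\Box_z}h<(1-\delta/4)a\}\big)\le e^{\mathfrak n(\mathbb Z^3)}.$$
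3. *$\mathbb Ee^{\langle g,Y\rangle}\le\exp(Ca\|g\|_1+C\|g\|_2^2)$. Moreover, $\sup_{\Box_z}(|h|+|\nabla h|)$ is at most $Ca$ plus a uniformly sub-Gaussian variable.*

Rather than (1.1), we work with
$$dY=(-Y+F(Y)+f)\,dt+\sqrt2\,dW, \tag{2.1}$$
where $W$ is a cylindrical Wiener process and $f$ is an adapted forcing. By Lemma 2.2(a) the drift is Lipschitz. For $f=0$ the semigroup $P_t$ is reversible for $\pi$, as one sees by passing to the limit from $\Lambda$. We use three elementary properties.

**(D1)** The equation preserves order. Two solutions with the same noise satisfy
$$[Y_t-Y_t']_x\le e^{Ct}\Big([Y_0-Y_0']_x+\int_0^t[f_s-f'_s]_x\,ds\Big).$$
The same holds with $h$ in place of $Y$, and with $2\varepsilon$ in place of $\varepsilon$.

**(D2)** The law $P_t(Y,\cdot)$ satisfies the FKG inequality for monotone functions of $h$. Indeed, $h_t$ is an increasing function of the smoothed stochastic convolution. The latter is Gaussian with nonnegative covariances, so [Pi82] applies.

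**(D3)** By Girsanov's theorem, a forcing $f$ costs relative entropy at most $\frac14\mathbb E\int\|f\|_2^2$. A solution $U$ started at $Y_0+d$ agrees from time $1$ on with $U-(1-t)_+d$. The latter starts at $Y_0$ and has an additional forcing of energy $\lesssim\|d\|_2^2$.

The next lemma says that the minus phase can be inserted at surface cost.

**Lemma 2.4.** *There are stationary unforced solutions $Y^+,Y^-$, driven by the same $W$, with $\pm Y^\pm_t\sim\pi$ and $|Y^+-Y^-|\lesssim a$. For every finite union of blocks $O$, the field*
$$Y^O=Y_0^-1_O+Y_0^+1_{O^c}$$
*stochastically dominates a law $\pi_O$ with $\|d\pi_O/d\pi\|_{L^2(\pi)}^2\le e^{C\beta|\partial O|}$.*

*Proof.* Take a stationary coupling of the dynamics in $\Lambda\supset O$ with boundary values $\pm a$. The bound $|Y^+-Y^-|\lesssim a$ follows from Lemma 2.2(b) and $\int k<1$.

By Lemma 2.2(a), the glued process is a supersolution of (2.1) with forcing $-g$, where $g=Cae^{-\varepsilon\operatorname{dist}(\cdot,\partial O)}$. It therefore stays above the solution with the same initial value. That equation is reversible and ergodic for the measure proportional to $e^{-\langle g,Y\rangle}\pi_\Lambda$. By (D3), the law of the solution at time $1$ is absolutely continuous with respect to this measure. Taking time averages gives the domination.

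The density is bounded by Proposition 2.3(3) and Jensen's inequality. All statements survive averaging over translations and passing to the limit. ∎

## 3 Strategy of the proof

### 3.1 The linearized equation

Let $\mathfrak b_t(x)$ be a sum of at most four terms $b(Y^i_t,x)$. Let $J_{s,t}$ be the solution operator of
$$\partial_td=-(1-\kappa)d+(1+\Theta_0\mathfrak b)\,k*d,$$
and put $j_{s,t}(x)=(J_{s,t}e^{\varepsilon|\cdot-x|})(x)$. Then $|J_{s,t}d(x)|\le j_{s,t}(x)[d]_x$. By Lemma 2.2(c), $J$ dominates the evolution of differences of solutions.

Let $\mathbf E$ denote expectation for the random walk $x_\tau$ with jump kernel $k$, run backwards from $(t,x)$. Products over $\tau$ run over its jump times in $[s,t]$. The Dyson series and the Cauchy–Schwarz inequality give
$$j_{s,t}(x)\le e^{-2\kappa(t-s)}\Big(\mathbf E\prod_\tau\big(1+\Theta_0\mathfrak b_\tau(x_\tau)\big)^2\Big)^{1/2}. \tag{3.1}$$
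We therefore introduce
$$\mathcal Z^\Theta_{s,t}(Y,x)=\mathbf E\prod_\tau\big(1+\Theta b(Y_\tau,x_{\tau-})+\Theta b(Y_\tau,x_\tau)\big).$$
A large exponent $q$, depending only on $\theta$ and $\rho$, is chosen in Section 5. Put $p=100q$ and $\Theta=(2+2\Theta_0)^{4p}$, and let $\mathcal Z(t)=\mathbb E\mathcal Z^\Theta_{0,t}(Y^+,0)$. We will prove by induction on $T$ that
$$\mathcal Z(t)\le e^{\kappa t}\qquad\text{for all }t\le T. \tag{H$_T$}$$

**Lemma 3.1.** *Assume $(\mathrm H_T)$.*

1. *If the $Y^i$ are stationary unforced solutions with law $\pi$, then $\|j_{s,t}(x)\|_{L^p(\mathbb P)}\lesssim e^{-\kappa(t-s)}$ for $t-s\le T$. The same holds for the supremum over unit ranges of $s,t,x$.*
2. *Let $Y,Y'$ be two such solutions with the same noise after time $0$. Then for $t\le T$ we have $Y_t-Y'_t=e^{-t}(Y_0-Y_0')+d_t$, with $\|[d_t]_x\|_{L^{p/2}(\mathbb P)}\lesssim ae^{-\varepsilon t}$.*

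*Proof.* By (3.1) and the inequalities of Jensen and Hölder, $\mathbb Ej^p\le e^{-2\kappa p(t-s)}\mathcal Z(t-s)$. Both $k$ and $\mathfrak b$ change by a bounded factor under unit shifts in space. By Duhamel's formula so does $j$. Together with the bounded growth over unit times, this gives the local suprema.

For (2), note that $d$ solves the linearized equation with a source of size $e^{-t}[h_0-h_0']_x$. Apply (1) and Proposition 2.3(3). ∎

### 3.2 Slow sets and the induction

Write $\mathcal E(u)=\mathbb E_\pi\|\nabla u\|_2^2$, where the gradient is taken in $Y$. The core of the paper is the statement that a rare decreasing event cannot be left slowly.

**Proposition 3.2.** *Let $C_*<\infty$, and let $\lambda$ be small depending on $C_*$. Assume $(\mathrm H_T)$ for some $T\ge\beta/C_*$, and let $T^{0.99}\le H\le C_*T$. Then there is no decreasing $C^1$ function $u$ of $h$, with values in $[0,1]$, such that*
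$$|u(h)-u(h')|\le e^{C_*T}[h-h']_0,\qquad\pi(u=1)=e^{-H},\qquad\mathcal E(u)+\pi(u>0)\le C_*e^{-H}.$$

**Proposition 3.3.** *For small $\lambda$, $(\mathrm H_T)$ holds for every $T$.*

*Proof.* Let $\mathcal L$ generate $P_t$, and set
$$\mathcal Ku(Y)=\int k(y)\Big[\big(1+\Theta b(Y,0)+\Theta b(Y,y)\big)u(Y(\cdot+y))-u(Y)\Big]dy.$$
By translation invariance, $\mathcal K$ is bounded and self-adjoint on $L^2(\pi)$. Let $u_t=e^{t(\mathcal L+\mathcal K)}1$. The Feynman–Kac formula and reversibility give
$$\|u_t\|_1=\mathcal Z(t),\qquad\|u_t\|_2^2=\mathcal Z(2t).$$
Thus $\log\mathcal Z$ is convex. Since $\mathcal Z$ is nondecreasing, $\mathcal E(u_t)\le\|\mathcal K\|\,\|u_t\|_2^2$. By (D1), $u_t$ is a decreasing $C^1$ function of $h$, with $1\le u_t\le e^{Ct}$ and Lipschitz constant at most $e^{Ct}$.

Proposition 2.3 gives $\mathbb E_\pi b\le e^{-c\beta}$, hence $\mathcal Z(t)\le1+e^{Ct-c\beta}$. So $\log\mathcal Z(T_0)\le1$ for $T_0=c'\beta$.

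Assume $(\mathrm H_T)$ with $T\ge T_0$, and write $u=u_T$. We claim that
$$\|u\|_2\le e^{T^{0.99}}\|u\|_1 .$$
To see this we use dyadic truncation, as in [BGL14]. Let $\psi$ increase smoothly from $0$ to $1$ on $[1,2]$. Put $u^{(i)}=\psi(2^{-i}u)$ and $p_i=\pi(u\ge2^{i+1})$. Then
$$\sum_i4^ip_i\asymp\|u\|_2^2,\qquad\sum_i4^i\big(\mathcal E(u^{(i)})+p_{i-1}\big)\lesssim\|u\|_2^2 .$$
By Markov's inequality, the levels with $p_i>e^{-T^{0.99}}$ contribute $\lesssim e^{T^{0.99}}\|u\|_1^2$ to the first sum. Those with $p_i<e^{-C_*T}$ contribute $o(1)$ if $C_*$ is large. If the claim failed, some remaining level would satisfy $\mathcal E(u^{(i)})+p_{i-1}\le C_*p_i$. This contradicts Proposition 3.2.

The claim gives
$$\frac{\log\mathcal Z(2T)}{2T}\le\frac{\log\mathcal Z(T)}T+T^{-0.01}.$$
Along $T=2^nT_0$ these ratios therefore stay below $\kappa$. Convexity then gives $(\mathrm H_{2T})$. ∎

### 3.3 Holding, moving and filling a droplet

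Suppose that a function $u$ as in Proposition 3.2 exists. Let
$$\varpi\propto(u+e^{-H/2})^2\pi,\qquad f=2\nabla\log(u+e^{-H/2}).$$
Then
$$\varpi(u=1)\gtrsim1,\qquad\operatorname{Ent}(\varpi|\pi)\lesssim H,\qquad\mathbb E_\varpi\|f\|_2^2\lesssim1 .$$

From now on, $Y$ is the stationary solution of (2.1) with forcing $f(Y)$ and law $\varpi$. One should think of a droplet that is held in place at bounded cost per unit time.

We couple $Y$ with $Y^\pm$ conditionally independently given $W$. The joint process is stationary, and the increments of $W$ after time $t$ are independent of its past $\mathcal F_t$. The differences $Y-Y^\pm$ are continuous functions. Put
$$D^\pm_t(x)=[Y_t-Y^\pm_t]_x,\qquad D=D^+\wedge D^- .$$
Thus $D$ is small in the bulk of either phase. We also set
$$N=T^2,\qquad\chi(x)=e^{-|x|/N},\qquad R=\lceil\log^2a\rceil,\qquad s_0=\lceil\beta^{-0.8}H\rceil .$$

The first of our two statements says that the droplet has area not much larger than $H/\beta$, and that its shape carries little information.

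**Proposition 3.4.**

1. *We have $\mathbb E\sum_z\chi\,(D_0\wedge1)^2\lesssim\beta^{-0.9}H$ and $\mathbb E\int\chi\,(Y_0^--Y_0)_+^2\lesssim H^{0.01}$.*
2. *There are $\mathcal F_0$-measurable sets $P_0,\dots,P_R,P_*\subset\mathbb Z^3\cap B_{N/2}$, each of Shannon entropy $\lesssim s_0$, with the following properties.*
   - *Every $z\in B_{N/3}$ with $D_0^-(z)<D_0^+(z)$ or $D_0(z)\ge a^{0.8}$ is within distance $3R$ of their union.*
   - *For $n\ge1$, the blocks of $P_n$ are low for $Y_{-n}$.*
   - *Each block of $P_0$ is low for $Y_0$ or for $-Y_0^-$.*
   - *$\mathbb E|P_*|\lesssim\beta^{-1.1}H$.*

The second says that the droplet is in fact much smaller than its cost $H$ suggests.

**Proposition 3.5.** *Let $S\subset B_{N/2}$ be a random Frostman set with $|S|\le s_0$ and $\mathsf H(S)\lesssim s_0$. Then, for every $t$,*
$$\mathbb E\,\#\{z\in S:z\text{ is low for }Y_t\}\lesssim\beta^{-1.1}H .$$

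Together they allow us to create the event $\{u>0\}$ at a cost much smaller than $H$.

*Proof of Proposition 3.2.* For $0\le n\le R$, choose a maximal Frostman subset of $P_n$ by a deterministic rule. Let $S_n$ consist of its first $s_0$ points, or of all its points if there are fewer.

Proposition 3.5 gives $\mathbb E|S_n|\lesssim\beta^{-1.1}H$. For $n=0$ we also use (1.3) and Proposition 2.3(2), which bound the expected number of blocks of $S_0$ that are low for $-Y^-_0$ by $Cs_0/\beta$. Hence the event $\mathcal G$ that $|S_n|<s_0$ for all $n$ has probability $1-o(1)$.

Take the covering cubes associated with the $S_n$ and the blocks of $P_*$. Enlarge each by $3R$, and let $O$ be their union. Then
$$\mathbb E|\partial O|\lesssim R^3\beta^{-1.1}H,\qquad\mathsf H(O)\lesssim Rs_0 .$$
On $\mathcal G$, every block of $B_{N/3}$ outside $O$ has $D_0^+=D_0<a^{0.8}$. So, by Proposition 3.4(1), the function $d=1_{\mathcal G}1_{B_{N/4}}(Y^O-Y_0)_+$ satisfies
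$$\mathbb E\|d\|_2^2\lesssim a^{1.6}\beta^{-0.9}H+H^{0.01}\lesssim\beta^{-0.1}H .$$

Given $O$ and $Y^O$, sample $Y'\le Y^O$ from the monotone coupling that Lemma 2.4 provides for this value of $O$. The conditional law of $Y'$ given $O$ has mean entropy at most $\mathsf H(O)$ relative to $\pi_O$. By the entropy inequality,
$$\operatorname{Ent}(Y'|\pi)\le2\mathsf H(O)+C\beta\,\mathbb E|\partial O| .$$
Let $U$ solve (2.1) from $Y'-d$, with the noise and the forcing of $Y$. By (D3),
$$\operatorname{Ent}(U_1|\pi)\lesssim\beta^{-0.05}H. \tag{3.2}$$

On $\mathcal G$ we have $U_0\le Y_0+1_{B_{N/4}^c}(Y^O-Y_0)_+$. Since $N=T^2$, (D1) and the a priori bound (5.1) below show that, on $\mathcal G$ and outside an event of probability $o(1)$,
$$[(\rho*U_1-h_1)_+]_0\le e^{-2C_*T}.$$
As $u$ is decreasing and Lipschitz,
$$\mathbb P(u(U_1)>0)\ge\varpi(u=1)-o(1)\gtrsim1 .$$
But $\pi(u>0)\lesssim e^{-H}$, so $\operatorname{Ent}(U_1|\pi)\gtrsim H$. This contradicts (3.2). ∎

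## 4 The spectral gap inequality

*Proof of Theorem 1.1.* By Proposition 3.3, Lemma 3.1(2) holds for all times. Apply it with independent initial data. This gives $\operatorname{Var}_\pi P_t\Psi\le C_{\Psi,a}\,e^{-2\varepsilon t}$ for every cylindrical $\Psi$.

These functionals are dense in $L^2(\pi)$. By the spectral theorem, $-\mathcal L$ has gap at least $\varepsilon$, that is,
$$\operatorname{Var}_\pi\Psi\le\varepsilon^{-1}\mathcal E(\Psi).$$

Now let $\Phi$ be a cylindrical functional of $\varphi$, and put $\Psi(Y)=\mu_{\sqrt\theta h}(\Phi)$. Then $\nabla\Psi=\sqrt\theta\,\rho*\operatorname{Cov}(\Phi,\varphi\,|\,Y)$. By Proposition 2.1(2) and the Cauchy–Schwarz inequality,
$$\|\nabla\Psi\|_2^2\le\theta\|G\|_1\operatorname{Var}(\Phi|Y).$$
Using Proposition 2.1(4) in the last step, we obtain
$$\operatorname{Var}_{\nu^+}\Phi=\mathbb E\operatorname{Var}(\Phi|Y)+\operatorname{Var}_\pi\Psi\lesssim\mathbb E\operatorname{Var}(\Phi|Y)\lesssim\mathbb E_{\nu^+}\|D\Phi\|^2 .$$

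Finally, stationarity and Proposition 2.3 give $\sqrt\theta\,\mathbb E_{\nu^+}\varphi=\mathbb E_\pi F=\mathbb E_\pi h\ge a/2$. ∎

*Proof of Remark 1.2.* Let $O$ be a cube of side $\ell$, and let $O'$ be the concentric cube of side $\ell-2$. Markov's inequality gives $\mathbb P(\int_{O'}h^-\le0)\ge\frac12$. By Lemma 2.4,
$$\pi\Big(\int_{O'}h\le0\Big)\ge\tfrac14e^{-C\beta\ell^2}.$$
On the other hand, $Y$ equals $\sqrt\theta\rho*\varphi$ plus an independent white noise. By Herbst's argument, a log-Sobolev inequality for $\nu^+$ would bound this probability by $e^{-c\ell^3}$. ∎

## 5 Proof of intermediate statements

We keep the setting of Section 3.3.

Since $u$ is a decreasing function of $h$, the function $-f$ is the convolution of $\rho$ with a positive measure. Its local suprema are therefore bounded by local averages. Hence
$$\bar f_t(x)=\Big(\int_0^\infty e^{-\varepsilon s}[f_{t-s}]_x^2\,ds\Big)^{1/2}\qquad\text{satisfies}\qquad\mathbb E\int\bar f_t^2\lesssim1 .$$
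Also $\bar f_s(y)\le e^{\varepsilon(t-s)+\varepsilon|x-y|}\bar f_t(x)$ for $s\le t$. Lemma 2.2(b) and (D1) give
$$D^\pm\lesssim a+\bar f,\qquad D^\pm_t\lesssim e^{C_1s}\big(D^\pm_{t-s}+\bar f_t\big), \tag{5.1}$$
where $C_1$ depends only on $\theta$ and $\rho$.

Take $\mathfrak b=b(Y^+)+b(-Y^-)$ in the definition of $j$, and put
$$X_t(x)=\sup_{s\le T}e^{2\varepsilon s}j_{t-s,t}(x),\qquad g_t(x)=\big([Y_t^+-Y_t^-]_x\wedge1\big)^{-1}.$$
Both have bounded $p$-th moments. For $X$ this is Lemma 3.1. For $g$, apply Proposition 2.3(2) to a segment: the distance to a block on which both $Y^\pm$ are in their own phase has tails $e^{-c\beta n}$.

Fix
$$\gamma=1/200,\qquad\alpha=\min\big(0.01,\ \varepsilon/(8C_1)\big),$$
and a power of two $L_1\asymp(\log H)^{2000}$. An event is *negligible* if its probability is $\lesssim H^{-100}$. Since $\sum\chi\lesssim H^7$, such events can be ignored in the sums below. We choose $q$ so large, depending on $\alpha\gamma$, that every event which we call negligible on the basis of a $q$-th moment is so.

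A point $z$ is *exceptional* at a given integer time if, within space-time distance $L_1^2$, we have $\bar f>H^{-3\gamma}$, or $X>H^{\gamma/2}$, or $g>H^\gamma$ at an integer time. Then
$$\mathbb E\sum\chi1_{\rm exc}\lesssim H^{6.5\gamma}.$$
We measure the size of the droplet by
$$w=(D\wedge1)^\alpha1_{D\ge H^{-2\gamma}},\qquad\mathcal A=\mathbb E\sum_z\chi\big(w+H^{-\alpha\gamma/2}1_{w>0}\big)+H^{7\gamma}.$$
The quantity $\mathcal A$ is finite and independent of time.

### 5.1 The droplet sees a typical environment

A nonnegative field $\mathfrak g(z)$, depending only on $(W,Y^+,Y^-)$, is *regular of size $M$* if $\|\mathfrak g(z)\|_{L^q}\lesssim M$ and
$$\|\mathfrak g(z)-\mathfrak g^{(L)}(z)\|_{L^q}\lesssim Me^{-\varepsilon L/4}\qquad\text{for }L\le L_0:=\lfloor\gamma\log H/(2C_1)\rfloor .$$
Here $\mathfrak g^{(L)}$ is the conditional expectation of $\mathfrak g$ given the increments of $W$ after time $-L$.

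**Lemma 5.1.** *If $\mathfrak g$ is regular of size $M$, then $\mathbb E\sum\chi w_0\mathfrak g\lesssim M\mathcal A$.*

*Proof.* Let $w'$ be the restriction of $w_0$ to non-exceptional points with $D_0\ge H^{-\gamma}$. By (5.1),
$$w'\lesssim e^{\alpha C_1L}w_{-L}\qquad\text{for }L\le L_0 .$$
The increment $\mathfrak g^{(L)}-\mathfrak g^{(L-1)}$ is independent of $w_{-L}$. Telescoping gives
$$\mathbb E\sum\chi w'\mathfrak g^{(L_0)}\lesssim M\mathcal A\sum_Le^{(\alpha C_1-\varepsilon/4)L}\lesssim M\mathcal A .$$
Outside negligible events we have $|\mathfrak g-\mathfrak g^{(L_0)}|\le M$ and $\mathfrak g\le MH^{\alpha\gamma/2}$. It remains to note that $w_0-w'\le H^{-\alpha\gamma}1_{w>0}+1_{\rm exc}$. ∎

We apply the lemma to the following fields, whose regularity is checked in Appendix C.

**(R1)** The fields $g_0$ and $g_0^2$ are regular of size $1$.

**(R2)** Let $K_t(x)=a+\int_0^\infty e^{-\varepsilon s}[\nabla h^+_{t-s}]_x\,ds$ and $\Xi_t(x)=[X_tK_t]_x$. Then $\Xi_0^2$ is regular of size $\beta$.

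**(R3)** Let $\Theta_n=(1+\Theta_0)^{8n}$. For $L\le L_1$ and any $y$, the field $e^{-\kappa L}\mathcal Z^{\Theta_1}_{0,L}(\pm Y^\pm,y)\,g_0(z)$ is regular of size $e^{-\kappa L/2}$.

**(R4)** Let $\eta=\kappa/(1+\Theta_0)$, and define
$$n_t(z)=[h_t^+1_{B(z,R-2)^c}]_z+\sup_{s\in[t,t+1]}\Big[\rho*\int_t^se^{r-s}dW_r\Big]_z,$$
$$g^\flat_t(z)=1\wedge\Big(\frac2\eta\sup_{[t,t+1]\times\Box_z}\mathfrak b+\big(n_t(z)-a^{0.8}\big)_+\Big).$$
Then $g_0^\flat$ is regular of size $e^{-a}$.

### 5.2 Discrepancies come from bad blocks

**Lemma 5.2.** *There are sets $\mathcal B_n\subset\mathbb Z^3$, $n\ge1$, such that*
$$D_0(x)\lesssim\sup_{n\ge1,\ z\in\mathcal B_n}e^{-\varepsilon(n+|x-z|)}\big(D_{-n}(z)\wedge a\big)+\bar f_0(x).$$
*For every $z\in\mathcal B_n$, at least one of the following holds:*

- *$g^\flat_{-n}(z)=1$;*
- *$\bar f_{1-n}(z)\ge a^{0.8}$;*
- *$B(z,R)$ contains both a bad block and a low block for $Y_{-n}$.*

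*Proof.* For $\sigma=\pm$, let $\mathcal G^\sigma$ be the closed set of space-time points where $b(\sigma Y)+\mathfrak b\le\eta$. These two sets are disjoint. On $\mathcal G^\sigma$ we have $D^{-\sigma}\gtrsim a$, so (5.1) gives $D^\sigma\lesssim D+\bar f$ there. Let $\mathcal B$ be the closure of the complement of $\mathcal G^+\cup\mathcal G^-$. Let $\mathcal B_n$ consist of those $z$ for which $\mathcal B$ meets $[-n,1-n]\times\Box_z$.

Suppose $(t,x)\in\mathcal G^\sigma$, and let $y'$ attain the supremum defining $D^\sigma_t(x)$. There are two cases.

- If $(t,y')\notin\mathcal G^\sigma$, the segment from $x$ to $y'$ contains a point $y$ with $(t,y)\in\mathcal B\cap\mathcal G^\sigma$. Then $D^\sigma_t(x)\le e^{-\varepsilon|x-y|}D^\sigma_t(y)$.
- If all maximizers lie in $\mathcal G^\sigma$, Lemma 2.2(c) gives $\partial_tD_t^\sigma(x)\le-\varepsilon D_t^\sigma(x)+[f_t]_x$.

Integrate backwards in time until the first case occurs or $(t,x)$ reaches $\mathcal B$. Then use (5.1) to pass to integer points and to truncate at $a$. This proves the inequality, which is immediate if $(0,x)\in\mathcal B$.

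Now assume $g^\flat_{-n}(z)<1$ and $\bar f_{1-n}(z)<a^{0.8}$. If $B(z,R)$ contains no low block, then at time $-n$
$$[((1-\delta/2)a-h)_+]_z\lesssim a^{0.8}.$$
The constant $(1-\delta/2)a$ is a subsolution of the noiseless equation, so this bound persists for a unit time. Thus $b(Y)=o(1)$ on $[-n,1-n]\times\Box_z$, and $z\notin\mathcal B_n$. If $B(z,R)$ contains no bad block, the same argument applies to $Y$ or to $-Y$. ∎

### 5.3 Isolated discrepancies heal

**Lemma 5.3.**

1. *For dyadic $L$ with $\beta^{10}\le L\le L_1$, summing over the dyadic cubes of side $L$,*
$$\mathbb E\sum_Q\max_Q\chi w\lesssim L^{-1/5}\mathcal A .$$
2. *We have $\mathbb E\sum\chi1_{w>0}\lesssim L_1^3\mathcal A$ and $\mathbb E\sum\chi(D\wedge1)^2\lesssim\mathcal A$.*

*Proof.* Fix a cube $Q$ of side $L\le L_1$ with no exceptional point at time $L$. Let $B\subset B'$ be concentric cubes whose sides are successively large constant multiples of $L$. Put
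$$\mathfrak m=\sum_{z\in B}w_0(z)g_0(z).$$
By Lemma 5.1, $\mathbb E\sum_Q\chi(Q)\mathfrak m\lesssim\mathcal A$, where $\chi(Q)=\max_Q\chi$.

*Step 1: small mass implies small energy.* Label each $z\in B$ by the sign attaining the minimum in $D_0(z)$. If two neighbours have different labels, then $D^+\asymp D^-$ there. Since $D^++D^-\ge1/g$, this forces $wg\gtrsim1$.

By the isoperimetric inequality in $B$, all but $C\mathfrak m^{3/2}$ points carry the same label $\sigma$. Hence $d=(Y_0-Y_0^\sigma)1_B$ satisfies
$$\|d\|_2^2\lesssim\beta(\mathfrak m+\mathfrak m^{3/2})+1 .$$
If $\mathfrak m\le c$ for a small constant $c$, then $D_0^\sigma<1$ on $B$ and $\|d\|_2^2\lesssim1$. So $\|d\|^2_2\le C\sqrt L$ in each of the two cases
$$\mathfrak m\le c,\qquad\text{or}\qquad\mathfrak m\le L^{1/5}\ \text{ and }\ L\ge\beta^{10}. \tag{5.2}$$

*Step 2: comparison with equilibrium.* Replace $d$ by $0$ when this energy bound fails. Let $\tilde f$ be $f1_B$, stopped when its energy reaches $1$. In the non-exceptional situation it is never stopped.

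Let $Y^1$ and $Y^2$ solve (2.1) with forcing $\tilde f$, starting from $Y_0^\sigma$ and $Y_0^\sigma+d$. Let $j^*$ be the supremum over $B'$ of $j_{0,L}$, formed with $b(\sigma Y^1)+b(\sigma Y^2)$.

By (D3), after time $1$ both $Y^i$ are obtained from $Y^\sigma$ by an adapted forcing of energy $\lesssim\sqrt L$. Combining (3.1), Girsanov's theorem and the Cauchy–Schwarz inequality, we get for $n\le q$
$$\mathbb E[(j^*)^n|\mathcal F_0]\lesssim e^{-2\kappa nL+C\sqrt L}\sum_{y\in B',\,\pm}\mathbb E\big[\mathcal Z^{\Theta_n}_{0,L}(\pm Y^\pm,y)\,\big|\,\mathcal F_0\big]. \tag{5.3}$$
In particular $\|j^*\|_{L^q}\lesssim e^{-\kappa L}$.

Under (5.2) we claim that, for $y\in Q$,
$$D_L(y)\lesssim(j^*+e^{-L})D_0^\sigma(y)+H^{\gamma/2}\bar f_L(y). \tag{5.4}$$
We estimate three differences.

- The data and forcings of $Y$ and $Y^2$ agree on $B$. By (D1) with $2\varepsilon$, we get $[Y_L-Y^2_L]_y\le e^{-L}(D_0^\sigma+\bar f_L)(y)$.
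- The processes $Y^2$ and $Y^1$ have the same forcing, so $|Y_L^2-Y_L^1|\le J_{0,L}|d|$. Outside $B'$ we use (D1) again. This gives the first term of (5.4).
- As long as $|Y^1-Y^\sigma|\le1$ everywhere, Lemma 2.2(c) gives $|Y^1-Y^\sigma|\lesssim X\bar f$. This is $o(1)$ within distance $L_1^2/2$ of $Q$, and farther away the difference is tiny by (D1). So the condition holds up to time $L$, which gives the last term.

*Step 3: proof of (1).* Assume $\mathfrak m\le L^{1/5}$ and $D_L(y)\ge H^{-\gamma}$. Outside a negligible event $j^*\le H^{\gamma/2}$, so (5.4) forces $D_0^\sigma(y)\ge H^{-2\gamma}$. Then $D_0^\sigma(y)^\alpha\lesssim a^\alpha\mathfrak m$, because either $y$ has label $\sigma$ or $\mathfrak m\gtrsim1$. Therefore
$$\max_Qw_L\lesssim L^{-1/5}\mathfrak m+a^\alpha(L^{-2}+L^{2/\alpha}j^*)\mathfrak m+H^{-\alpha\gamma}\sum_{y\in Q}1_{w_L(y)>0}.$$
Multiply by $\chi(Q)$ and sum. The term $j^*\mathfrak m$ is controlled by (5.3) with $n=1$, Lemma 5.1 and (R3). Exceptional cubes contribute $H^{6.5\gamma}\le L^{-1/5}\mathcal A$.

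*Step 4: proof of (2).* Take $L=L_1$. If $\mathfrak m\le c$, then outside a negligible event (5.4) gives
$$D_L\lesssim H^{-100}+H^{\gamma/2}\bar f_L\qquad\text{on }Q.$$
In particular $w_L=0$ on $Q$, and these cubes contribute $\lesssim H^\gamma$ to $\mathbb E\sum\chi D^2$. The remaining cubes have expected weighted volume $\lesssim L_1^3\mathcal A$. On them we use $(D\wedge1)^2\le w+H^{-4\gamma}$. ∎

### 5.4 Proof of Proposition 3.4

*Entropy bounds.* A subset of a dyadic cube can be encoded by recording, for each occupied dyadic subcube, which of its eight children are occupied. Its Shannon entropy is thus $\lesssim1+\sum_L\mathbb EN_L$, where $N_L$ counts the occupied cubes of side $L$.

Write $\mathbb E\sum_Q\max_Q\chi w=r_L\mathcal A$. The numbers $r_L\le1$ decrease in $L$, and Lemma 5.3(1) gives
$$\sum_{L\le H^3,\ L\text{ dyadic}}r_L^{1/2}\lesssim\beta^{0.01}.$$
Indeed, if $L_1<\beta^{10}$ there are only $O(\beta^{0.005})$ terms. Otherwise there are $O(\log\beta)$ scales below $\beta^{10}$, and the rest contribute $O(1+L_1^{-1/10}\log H)$. It follows that
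$$\int_{H^{-20}}^1\mathsf H(\{\chi w\ge s\})\,ds\lesssim\beta^{0.01}\mathcal A. \tag{5.5}$$

Next, let $\mathcal P$ be the set of $z\in B_N$ which are exceptional or satisfy $wg\ge c$. By the Cauchy–Schwarz inequality and (R1),
$$\mathbb EN_L(\mathcal P)\lesssim r_L^{1/2}\mathcal A+H^{6.5\gamma}.$$
Consequently,
$$\text{every random subset of the }R\text{-neighbourhood of }\mathcal P\text{ has entropy }\lesssim\beta^{0.01}\mathcal A. \tag{5.6}$$

*The size of the droplet.* By (1.3) and Proposition 2.3(1), any random finite set $P$ satisfies
$$\mathbb E\#\{z\in P:z\text{ bad for }Y_0\}\lesssim\beta^{-1}\big(H+\mathsf H(P)+\mathbb E|P|\big).$$
Apply this to the translates of $\{\chi w\ge s\}$ by integer vectors of length at most $R$. Integrating in $s$ and using (5.5) gives
$$\mathbb E\sum_z\chi w\,1_{\{B(z,R)\text{ contains a bad block}\}}\lesssim R^3\beta^{-1}(H+\beta^{0.01}\mathcal A)+1 .$$
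Now raise the inequality of Lemma 5.2 to the power $\alpha$, at non-exceptional points with $D_0\ge H^{-\gamma}$. Sources with $\bar f\ge a^{0.8}$ are too far from such points to matter. Using (R4) and Lemma 5.3(2), we obtain
$$\mathcal A\lesssim a^\alpha R^3\beta^{-1}(H+\beta^{0.01}\mathcal A)+\big(a^\alpha e^{-a}+H^{-\alpha\gamma/2}L_1^3\big)\mathcal A+H^{7\gamma}.$$
Since $H\gtrsim\beta^{0.99}$, this yields
$$\mathcal A\lesssim\beta^{-0.9}H. \tag{5.7}$$
The first bound in (1) now follows from Lemma 5.3(2).

For the second bound, compare $Y^-$ with fields below it. For such fields Lemma 2.2(c) holds with $b(-Y^-)$ alone. Hence
$$(Y^--Y)_+\lesssim X(\bar f+ae^{-\varepsilon T}).$$
We use this when $X\le H^{\gamma/2}$, and (5.1) on the negligible complement.

*The sets.* All sets are restricted to $B_{N/2}$.

- Let $P_0=\{D_0^-<D_0^+\wedge a^{0.8}\}$.
- For $1\le n\le R$, let $P_n$ consist of the low blocks of $Y_{-n}$ within distance $R$ of $\{w_{-n}=1\}$.
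- Let $P_*$ consist of the $z$ such that, for some $1\le n\le R$, either $\bar f_{1-n}(z)\ge ca^{0.8}$ or $w_{-n}(z)=g^\flat_{-n}(z)=1$.

The covering property follows from Lemma 5.2. Indeed, if $D_0(x)\ge a^{0.8}$, then either $\bar f_0(x)\ge ca^{0.8}$, or there is a source with $w=1$ within space-time distance $C\log a$. The assertions about low blocks are immediate, and
$$\mathbb E|P_*|\lesssim R(\beta^{-0.8}+e^{-a}\mathcal A)\lesssim\beta^{-1.1}H .$$
The entropy bounds follow from (5.6) and (5.7). For $P_0$, note that $\{D^-<D^+\}$ is determined by its boundary and one bit. This boundary lies in $\mathcal P$ by Step 1 of Lemma 5.3. ∎

### 5.5 Proof of Proposition 3.5

By stationarity we may take $t=T_*:=\beta^{-0.1}H$, which is at most $T$.

*Step 1: moving one copy.* Let $v\in\mathbb R^3$ with $|v|\lesssim\beta^{-1/4}H^{-1/2}$. We construct an adapted control $\mathfrak c$ such that the solution of
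$$d\bar Y=\big(v\cdot\nabla\bar Y-\bar Y+F(\bar Y)+f+\mathfrak c\big)dt+\sqrt2\,dW,\qquad\bar Y_0=Y_0, \tag{5.8}$$
stays close to $Y$. Here $f=f(Y_t)$.

Put
$$\zeta_t=\int_0^te^{-s}(v\cdot\nabla Y_{t-s})(\cdot+vs)\,ds .$$
By (5.1), $[\rho*\zeta]_x\lesssim|v|(K+\bar f)(x)$. Let $\vartheta(x)\in[0,1]$ be a Lipschitz function of $D(x)+[\rho*\zeta]_x+[e]_x$, equal to $0$ below $1$ and to $1$ above $2$. Define $e$ by $e_0=0$ and
$$\partial_te=v\cdot\nabla e-e+(1-\vartheta)\big(F(Y+\zeta+e)-F(Y)\big).$$
Then $\bar Y=Y+\zeta+e$ solves (5.8) with
$$\mathfrak c=-\vartheta\big(F(\bar Y)-F(Y)\big).$$
The cutoff gives $|e|\lesssim1$.

Where $\vartheta<1$, all fields involved are close to $Y^+$ or to $Y^-$. By Lemma 2.2, the last term in the equation for $e$ is therefore bounded by
$$(1+\Theta_0\mathfrak b)\,k*|e|+C[\rho*\zeta]_x .$$
Under a shift by $vs$, this expression changes by at most a factor $e^{C|v|s}$. In Duhamel's formula, the transport term is thus absorbed by the extra $\kappa$ in the definition of $J$. We obtain
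$$|e|\lesssim|v|X(K+\bar f).$$

Since $|v|a\lesssim H^{-0.24}$, the event $|v|\Xi\ge c$ is negligible. Outside negligible events, therefore,
$$\mathfrak c^2\lesssim v^2\big(1_{D\ge1/2}\,\Xi^2+H^\gamma\bar f^2\big),$$
while always $\mathfrak c^2\lesssim1+v^2(K+\bar f)^2$. Lemma 5.1, (R2) and (5.7) give
$$\mathbb E\int_{B_N}\mathfrak c_t^2\lesssim v^2(\beta\mathcal A+H^\gamma)+1\lesssim1 .$$
So the cost of the motion is governed by the surface of the droplet rather than its volume.

Replace $\mathfrak c$ by $\mathfrak c1_{B_N}$ in (5.8). By (D1), this changes the solution on $B_{N/2+2}$ by at most $1$, outside a negligible event. Let $U^v_t$ be the resulting solution, translated by $vt$.

Because $F$ commutes with translations, $U^v$ solves (2.1) from $Y_0$. Its noise is a time-dependent translate of $W$, which is again a cylindrical Wiener process. Its forcing has expected energy $\lesssim T_*$.

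Finally, if $z\in B_{N/2}$ is low for $Y_{T_*}$, then
$$\inf_{\Box_z+vT_*}\rho*U^v_{T_*}<(1-\delta/4)a, \tag{5.9}$$
unless $[\rho*\zeta]_z\gtrsim a$ or a negligible event occurs. The expected number of such failures is $\lesssim\beta^{-1}$.

*Step 2: choosing many directions.* Let $m=\lceil\beta^{0.1}\rceil$ and $\ell=\lceil2\sqrt{ms_0}\rceil$. Let $y_1,\dots,y_m$ be uniform in $\mathbb Z^3\cap[0,\ell)^3$, independent of each other and of everything else. The velocities $v_i=y_i/T_*$ are admissible in Step 1.

Keep $z\in S$ in the set $S_i$ if every dyadic cube $Q\ni z+y_i$ satisfies
$$\sum_{i'\ne i}|(S+y_{i'})\cap Q|\le\ell(Q)^2 .$$
This is automatic when $\ell(Q)^2\ge ms_0$. For smaller cubes it fails with probability at most $ms_0\ell(Q)/\ell^3$, by Markov's inequality. Summing over scales, each point is kept with probability at least $\frac12$. The counting measure of the sets $S_i+y_i$, taken with multiplicity, satisfies the assumption of Proposition 2.3(2).

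*Step 3: moving all copies at once.* Let
$$\Psi_i(U)=c\beta\,\#\Big\{z\in S_i:\inf_{\Box_{z+y_i}}\rho*U<(1-\delta/4)a\Big\}.$$
Write $\mathcal N$ for the expectation that we want to bound. Apply (1.3) to $U^{v_i}_{T_*}$, conditionally on $Y_0$ and on $y_1,\dots,y_m$. With (5.9) this gives
$$\tfrac12c\beta\mathcal N\le\mathbb E\log\big(P_{T_*}e^{\Psi_i}\big)(Y_0)+C(T_*+s_0).$$
All the $\Psi_i$ are decreasing. By (D2), then (1.3) for $Y_0$, and then Proposition 2.3(2),
$$\sum_i\mathbb E\log\big(P_{T_*}e^{\Psi_i}\big)(Y_0)\le\mathbb E\log\big(P_{T_*}e^{\sum_i\Psi_i}\big)(Y_0)\lesssim H+ms_0 .$$
The cost $H$ of the initial droplet is paid only once. Dividing by $m$ gives
$$\beta\mathcal N\lesssim H/m+T_*+s_0\lesssim\beta^{-0.1}H .\qquad∎$$

The dimension enters in Step 2. The Frostman exponent is $d-1=2$, so the copies separate at distance of order $\sqrt H$. This is exactly the distance that can be covered cheaply in a time of order $H$.

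## Appendix A. Proof of Lemma 2.2

*The classical limit.* Fix a test function $f\ge0$ and put $\psi_\lambda(s)=\lambda\log\mu(e^{s\varphi(f)/\sqrt\lambda})$. By the Lee–Yang theorem and Hadamard's factorization,
$$\psi_\lambda'(s)/s=\int_0^\infty(1+ts^2)^{-1}\,\omega_\lambda(dt)$$
for a positive measure $\omega_\lambda$, whose moments are rescaled cumulants of $\varphi(f)$.

By Proposition 2.1(1), these moments converge to the sums of tree diagrams. Up to sign, the limits are the Taylor coefficients of $s^{-1}\int fu_s$, where $(1-\Delta)u_s+u_s^3=sf$. This function is real analytic on $\mathbb R$, so the limiting moment problem is determinate. Hence $\psi_\lambda'(s)\to\int fu_s$ for every real $s$.

Now let $f$ approximate the indicator of a large cube. By Proposition 2.1(1) and (2), boundary effects are of surface order, uniformly in $\lambda$. So for constant fields, $\sqrt\lambda\langle\varphi\rangle_{s/\sqrt\lambda}$ converges to the root $u$ of $u+u^3=s$.

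The limit of the rescaled map $F$ has one positive fixed point, with slope $\theta/(3\theta-2)<1$. By GHS, $F$ is concave on positive constants, so the slopes converge as well. This gives $a$ and the bound on $\mathcal V$. It also gives $\delta,\kappa$ with $F'((1-2\delta)a)\le1-5\kappa$.

*Parts (a) and (b).* Let $k_0$ be the derivative of $F$ with respect to $h$ at the constant $(1-2\delta)a$. Put
$$k=k_0*\rho+\eta'e^{-c_0|x|},$$
with $c_0$ and then $\eta'$ small. Part (a) follows from Proposition 2.1(1) and (2).

By GHS, $k_0$ dominates the derivative at every $h\ge(1-2\delta)a$. This gives the last bound in (b). The first follows by comparing $\pm h$ with $a+|h|$. The second follows from $|F(Y+d)-F(Y)|\le2F(|d|/2)$, which is Proposition 2.1(2).

*Part (c).* All tilts of $\mu$ have covariance at most $G$. Hence $\varphi(f)$ is sub-Gaussian under every tilt, and its cumulants of order three and four are bounded by products of $L^2$-norms.

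Let $f_1,f_2,f_3$ have unit $L^2$-norm and be supported near $x_1,x_2,x_3$. The function
$$s\mapsto\operatorname{Cov}_{g+sf_3}(\varphi(f_1),\varphi(f_2))$$
is $O(e^{-c|x_1-x_2|})$ and has bounded second derivative. By Landau's inequality and symmetry, the third cumulant decays exponentially in the diameter of $\{x_1,x_2,x_3\}$.

Interpolating between $h$ and $h\vee(1-2\delta)a$ now gives
$$DF(Y)(x,y)\le k_0*\rho(x-y)+Ce^{-c_0|x-y|}\big(1\wedge\sqrt I\big),$$
where
$$I=\int e^{-c_0|x-y'|}\big((1-2\delta)a-h(y')\big)_+^2dy' .$$
Under the assumption of (c), and since $\varepsilon\le c_0/100$, we have $1\wedge I\lesssim b(Y_1,x)+b(Y_2,x)+o(1)$. Young's inequality concludes the proof. ∎

## Appendix B. Proof of Proposition 2.3

It suffices to work under $\pi_\Lambda$. Put
$$|\xi|_z=\sup_x|\langle\xi,1_{\Box_z}\rho(x-\cdot)\rangle|,\qquad r=(Y-F(Y))1_\Lambda .$$

*Step 1: the residual is sub-Gaussian.* The Cameron–Martin formula and the convexity of $\mathcal W$ give $\mathbb Ee^{\langle r,g\rangle}\le e^{\|g\|_2^2/2}$. By Sobolev embedding, $|r|_z^2$ is bounded by a trace class quadratic form in $r1_{\Box_z}$. Gaussian linearization then yields
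$$\mathbb E\exp\Big(c\sum_zc_z|r|_z^2\Big)\le\exp\Big(C\sum_zc_z\Big),\qquad0\le c_z\le1. \tag{B.1}$$
The same holds with $\nabla\rho$ in place of $\rho$. Lemma 2.2(b) implies that $|Y-r|\lesssim a\omega_z$ on $\Box_z$, where
$$\omega_z=1+a^{-1}\sum_{z'}e^{-\varepsilon|z-z'|/2}|r|_{z'} .$$
This proves (3).

*Step 2: marked blocks.* Fix a small $\delta_1$ and put $\ell=C\log(1/\delta_1)$. Call a block *marked* if it is bad or if $|r|_z\ge\delta_1a$.

Suppose there is no marked block within distance $\ell$ of $z$. Then $h$ is close to $\sigma a$ there, for a single sign $\sigma$. Lemma 2.2(a), (b) and the maximum principle for $[Y-r-\sigma a]_z$ give
$$|Y-\sigma a|_z\lesssim\delta_1a\,\omega_z. \tag{B.2}$$

Let $P$ be finite, and let $\Gamma$ be the union of the blocks within distance $3\ell$ of $P$. Consider the event that all blocks of $P$ are marked, that no other marked block lies within distance $10\ell$ of $P$, and that the signs along $\partial\Gamma$ take prescribed values. We claim that its probability is at most $e^{-c\beta|P|}$.

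If $|r|_z\ge\delta_1a$ on half of $P$, this follows from (B.1). Otherwise at least half of $P$ is bad. Condition on this remaining event, and call its probability $e^{-E}$.

*Step 3: erasing the contours.* Apply Talagrand's inequality [Ta96] conditionally on $Y1_{\Gamma^c}$. On $\Gamma\cap\Lambda$ we can then write $Y=y+\xi$, where $\xi$ is a white noise and $\frac12\mathbb E\|y\|_2^2$ is at most the conditional entropy with respect to white noise. Put $y=a$ on $\Gamma\setminus\Lambda$.

We treat the connected components $\Gamma'$ of $\Gamma$ one after another. Each component of the complement of $\Gamma'$ has connected boundary, and so carries a sign $\sigma$. Suppose the exterior sign is $+$; the other case is symmetric. Write
$$Y=\hat Y+\xi1_{\Gamma'}+\hat\eta,\qquad\hat Y=y1_{\Gamma'}+\sigma a1_{\Gamma'^c},$$
so that $\hat\eta$ vanishes on $\Gamma'$. Replace $Y$ by $a+\xi'+\sigma\hat\eta$, where $\xi'$ is a fresh white noise on $\Gamma'\cap\Lambda$. This preserves the boundary condition.

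Define $\tilde\omega$ like $\omega$, with $|r|+\delta_1^{-1}(|\xi|+|\xi'|)$ in place of $|r|$. We claim that, with $\mathcal W(a)=0$,
$$\mathcal W(Y)-\mathcal W(a+\xi'+\sigma\hat\eta)=\mathcal W(\hat Y)+O\Big(\delta_1\beta\sum_{z\in\Gamma'}\tilde\omega_z^2\Big).$$
Removing $\xi$ and $\xi'$ produces such an error, since the magnetization is $O(a\tilde\omega)$. Removing $\hat\eta$ produces
$$\int_0^1\big\langle F(\hat Y+s\hat\eta)-\sigma F(a+s\sigma\hat\eta),\ \hat\eta\big\rangle\,ds .$$
On each component of the complement of $\Gamma'$, the two arguments agree up to the sign $\sigma$. As $F$ is odd, the first factor decays exponentially with the distance from $\Gamma'$. Within distance $\ell$ we use (B.2), and beyond it we gain a factor $e^{-c\ell}\le\delta_1$. This proves the claim.

Sign flips preserve white noise, and the entropy of the final law relative to $\pi_\Lambda$ is nonnegative. Subtracting this entropy from $E$ gives
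$$E\ge\sum_{\Gamma'}\mathbb E\Big[\frac12\int(\hat Y^2-a^2)-\mathcal W(\hat Y)\Big]-C\delta_1\beta\,\mathbb E\sum_{z\in\Gamma}\tilde\omega_z^2. \tag{B.3}$$
By (B.1) and the entropy inequality, the last term is $\lesssim\delta_1(\beta|\Gamma|+E)$.

*Step 4: the energy of a contour.* We have the chessboard bound
$$\mathcal W(\hat Y)\le\int dx\int_a^{\hat h(x)}F(s)\,ds .$$
To see this, regard $\mathcal W$ as a functional of $h$. Take the translates of $\hat h$ by the points of a fine grid in a large cube. Since covariances are nonnegative, replacing two of them by their maximum and minimum does not decrease the sum of the values of $\mathcal W$. After sorting, the functions are almost constant inside the cube, and equal to the quantiles of $\hat h$. Divide by the number of translates, let the mesh tend to zero, and let the cube grow.

The bracket in (B.3) is therefore at least
$$\frac12\int(\hat Y^2-\hat h^2)+\int\mathcal V(\hat h)\ \gtrsim\ \|\nabla\hat h\|_{H^2}^2+\int(|\hat h|-a)^2 ,$$
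where we used Plancherel's theorem and the smoothness of $\rho$. On $P$ we have $\hat h=\pm(h-\rho*\xi)$. By Sobolev embedding, the sum in (B.3) is at least $c\delta^2\beta|P|-C|\Gamma|$. Since $|\Gamma|\lesssim\ell^3|P|$, we obtain $E\ge c\beta|P|$ once $\delta_1$ is small.

*Step 5: summation.* Given a finite set $S$ of bad blocks, let $P$ consist of the marked blocks connected to $S$ by steps of length at most $10\ell$ through marked blocks. For $|P|=n$ there are at most $C^n$ choices of $P$ and of the signs. Hence
$$\pi_\Lambda(\text{all blocks of }S\text{ are bad})\le e^{-c\beta|S|},$$
which gives (1).

Every block counted in (2) belongs to, or is enclosed by, a connected cluster of bad blocks. The hull of a cluster of $n$ blocks has perimeter at most $6n$. By the boxing inequality [Gu60], it is covered by cubes with $\sum\ell(Q)^2\lesssim n$, so its $\mathfrak n$-measure is $\lesssim n$. Summing over families of disjoint clusters bounds the expectation in (2) by
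$$\exp\Big(\mathfrak n(\mathbb Z^3)\sum_{n\ge1}C^ne^{-c\beta n}\Big).\qquad∎$$

## Appendix C. Regularity of the fields (R1)–(R4)

Take an independent copy of the past of $(W,Y^+,Y^-)$ at time $-L$, and continue it with $W$. Denote the resulting objects by primes. Jensen's inequality gives
$$\|\mathfrak g-\mathfrak g^{(L)}\|_{L^q}\le\|\mathfrak g-\mathfrak g'\|_{L^q}.$$
At times after $-L/2$, Lemma 3.1(2) bounds the changes in $h^\pm$, $\nabla h^\pm$ and $Y^+-Y^-$ by $Cae^{-\varepsilon L/2}$. This holds for the norm $[\cdot]_x$, in $L^{p/2}(\mathbb P)$. Since $\mathbb E\mathfrak b\le e^{-c\beta}$, interpolation gives
$$\|b(\pm Y^\pm)-b(\pm Y'^\pm)\|_{L^{p/2}}\lesssim e^{-\varepsilon L/4}. \tag{C.1}$$

**(R1)** Put $\Delta=[Y^+-Y^-]_x$. Then $|g-g'|\le|\Delta-\Delta'|/(\Delta\Delta')$, and $a/\Delta$ has bounded moments.

**(R3)** Expand the difference of the two products over jump times one factor at a time. Then apply (C.1), Hölder's inequality and $(\mathrm H_T)$.

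**(R2)** The same expansion controls $X-X'$ for time lags up to $L/2$. Larger lags contribute $e^{-\kappa L/4}$ by Lemma 3.1(1). The bound for $K-K'$ is direct.

**(R4)** The field $g^\flat$ is Lipschitz in the paths of $h^\pm$. By Proposition 2.3, Gaussian tails and the comparison at the end of the proof of Lemma 5.2, its mean is at most $e^{-ca^{1.6}}$. Interpolating between these two facts gives the claim. ∎

## References

[AM93] M. Aizenman, S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. *Comm. Math. Phys.* 157 (1993).

[BB19] R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276 (2019).

[BD24] R. Bauerschmidt, B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77 (2024).

[BDW25] R. Bauerschmidt, B. Dagallier, H. Weber. Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.

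[BF84] A. Bovier, G. Felder. Skeleton inequalities and the asymptotic nature of perturbation theory for $\varphi^4$-theories in two and three dimensions. *Comm. Math. Phys.* 93 (1984).

[BFS83] D. Brydges, J. Fröhlich, A. Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. *Comm. Math. Phys.* 91 (1983).

[BGL14] D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[BM02] T. Bodineau, F. Martinelli. Some new results on the kinetic Ising model in a pure phase. *J. Stat. Phys.* 109 (2002).

[CGW22] A. Chandra, T. Gunaratnam, H. Weber. Phase transitions for $\phi^4_3$. *Comm. Math. Phys.* 392 (2022).

[CMST11] P. Caputo, F. Martinelli, F. Simenhaus, F. Toninelli. "Zero" temperature stochastic 3D Ising model and dimer covering fluctuations. *Comm. Pure Appl. Math.* 64 (2011).

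[CP96] M. Cassandro, E. Presutti. Phase transitions in Ising systems with long but finite range interactions. *Markov Process. Related Fields* 2 (1996).

[DHYZ25] P. Duch, M. Hairer, J. Yi, W. Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.

[DSS23] J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023).

[FO76] J. Feldman, K. Osterwalder. The Wightman axioms and the mass gap for weakly coupled $(\Phi^4)_3$ quantum field theories. *Ann. Physics* 97 (1976).

[GG26] S. Ganguly, R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

[Gu60] W. Gustin. Boxing inequalities. *J. Math. Mech.* 9 (1960).

[HF87] D. Huse, D. Fisher. Dynamics of droplet fluctuations in pure and random Ising systems. *Phys. Rev. B* 35 (1987).

[KT22] F. Kunick, P. Tsatsoulis. Gradient-type estimates for the dynamic $\varphi^4_2$-model. arXiv preprint, 2022.

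[LMST13] E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* 15 (2013).

[MS76] J. Magnen, R. Sénéor. The infinite volume limit of the $\phi^4_3$ model. *Ann. Inst. H. Poincaré A* 24 (1976).

[Pi82] L. Pitt. Positively correlated normal variables are associated. *Ann. Probab.* 10 (1982).

[PW26] J. Peroni, H. Weber. Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature. arXiv:2612.37339.

[SG73] B. Simon, R. Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. *Comm. Math. Phys.* 33 (1973).

[Ta96] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).
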